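\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\YY}{\mathbb Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\CZ}{C_{\mathsf Z}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\tPsi}{\widetilde\Psi}
\newcommand{\tf}{\widetilde f}
\newcommand{\para}[1]{\medskip\noindent\textit{#1}\ }

\title{Explosion and non-explosion for systems of singular stochastic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

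\begin{document}

\begin{abstract}
We study systems of interacting fields $(\partial_t-\Delta)u=F(u)\xi+g(u)$ on a torus of dimension $d\geq3$, with smooth bounded coefficients and a time-independent Gaussian noise with a power law spectrum. Over the whole range of the local solution theory, we determine the noises for which no such system explodes. Systems driven by three-dimensional white noise are globally well-posed. For every rougher noise some system explodes in finite time. Both facts come from a deterministic Hamilton--Jacobi system that governs the solutions with a large gradient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $d\geq3$ and let $\xi^1,\dots,\xi^\ell$ be independent, time-independent, centred Gaussian distributions on $\T^d=(\R/2\pi\mathbb Z)^d$, with common covariance
\[
\E[\xi^j(x)\xi^j(x')]=Q(x-x'),\qquad Q(y)=(2\pi)^{-d}\Big(1+\sum_{k\in\mathbb Z^d\setminus\{0\}}|k|^{2s}e^{ik\cdot y}\Big).
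\]
We measure their roughness by the number
\[
a:=2-\frac d2-s ;
\]
they have H\"older regularity $\alpha-2$ for every $\alpha<a$. White noise on $\T^3$ corresponds to $s=0$ and $a=1/2$. We consider $m$ interacting fields $u=(u^1,\dots,u^m)$ that solve
\begin{equation}\label{Eq}
(\partial_t-\Delta)u=\sum_{j=1}^\ell F_j(t,u)\,\xi^j+g(t,u),
\end{equation}
where $F_j,g:\R_+\times\R^m\to\R^m$ are smooth and bounded, with bounded derivatives of all orders. We assume throughout that
\begin{equation}\label{Range}
\max\Big(0,1-\frac d4\Big)<a<1.
\end{equation}
The upper bound makes the products in \eqref{Eq} singular. The lower bound is the condition under which the theory of regularity structures gives local in time solutions. For $d\geq4$ it allows the full subcritical regime.

The mean field systems of Bailleul \& Moench \cite{BM},
\begin{equation}\label{EqMF}
(\partial_t-\Delta)u^i=f(u^i,\mu^n_t)\,\xi^i+g(u^i,\mu^n_t),\qquad \mu^n_t=\frac1n\sum_{j=1}^n\delta_{u^j_t},
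\end{equation}
are of the form \eqref{Eq} when the interaction is pointwise. Their results, set on $\T^2$, are local in time, and their treatment of the limit equation relies on the fact that a \emph{scalar} equation \eqref{Eq} does not explode. This is not obvious. The function $F(u)$ oscillates at frequency $|\nabla u|$, so the deterministic bounds on $F(u)\xi$ are of the superlinear size $|\nabla u|^{2-\alpha}$. Scalar non-explosion was proved for $\alpha$ close to $1$ by Chandra, Feltes \& Weber \cite{CFW} and by Shen, Zhu \& Zhu \cite{SZZ,SZZ2}; see Bringmann \& Cao \cite{BC} for the related sine-Gordon model. Esquivel \& Schwarzfischer \cite{ES} recently obtained it in the full subcritical regime. The proofs in \cite{CFW,SZZ,ES} use the maximum principle, which fails as soon as two fields interact. We know of no published result that says whether a system \eqref{Eq} can explode. We answer this question for all the noises in the range \eqref{Range}.

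\begin{thm}\label{ThmMain}
Assume \eqref{Range}.
\begin{itemize}
\item[(a)] Let $a\geq1/2$. For all $m,\ell,F,g$, almost surely, the system \eqref{Eq} has a global solution for every continuous initial condition. This holds in particular for white noise on $\T^3$.
\item[(b)] Let $a<1/2$. There are time-independent coefficients $F,g$, with $m=\ell=6$, and smooth deterministic initial conditions $(u_0^n)_{n\geq1}$ such that, almost surely, for all $n$ large enough the solution started from $u_0^n$ explodes at time $2^{-n}$.
\end{itemize}
\end{thm}

Quantitative versions are given in Theorem \ref{ThmGlobal} and Theorem \ref{ThmExplosion}. The substance of the statement lies at and below $a=1/2$. The range $a>1/2$ comes at no extra cost and completes the dichotomy. Item (b) shows that the theorem of \cite{ES} has no analogue for systems, even for the most standard Gaussian noises.

\para{\S1. An effective Hamilton--Jacobi system.} Here is the mechanism, in heuristic terms. Suppose that $u$ is close to an affine function with slope $\Sigma\in\R^{m\times d}$. The second Picard iterate contains the term $DF(u)\xi\,(\partial_t-\Delta)^{-1}(F(u)\xi)$, whose expectation is infinite. Renormalization removes the value of this expectation at $\Sigma=0$. What is left is finite, and it is homogeneous in $\Sigma$ of degree
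\[
q:=2-2a\in(0,2).
\]
To describe it, set for a real-valued function $\Psi(t,z)$
\begin{equation}\label{Defh}
h_\Psi(t,z,\Sigma):=\mathsf c\int_{\R^d}\frac{\frac12\Psi(t,z+\Sigma y)+\frac12\Psi(t,z-\Sigma y)-\Psi(t,z)}{|y|^{d+q}}\,dy,
\end{equation}
and
\begin{equation}\label{DefH}
H(t,z,\Sigma):=\sum_{j=1}^\ell\sum_{b=1}^m\partial_{z^b}F_j(t,z)\,h_{F_j^b}(t,z,\Sigma).
\end{equation}
The constant $\mathsf c=\mathsf c(d,s)$ is defined in Appendix \ref{AppMean}. \emph{It vanishes if and only if the noise is white.} Theorem \ref{ThmEffective} shows that a solution with gradient of size $p\gg1$ follows the deterministic system
\[
(\partial_t-\Delta)u=H(t,u,\nabla u),\qquad |H(t,z,\Sigma)|\lesssim|\Sigma|^q,
\]
up to a forcing that is smaller than $p^q$ by a positive power of $p$. For $a\geq1/2$ the function $H$ grows at most linearly. For $a<1/2$ it is superlinear and, with several components, it can be made to drive an explosion.

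\para{\S2. The method.} The deterministic local theory controls such a solution only for a time $p^{-2}$, and we need much longer time steps. We prove stochastic estimates on the first two Picard iterates over a long step that hold \emph{simultaneously for all initial conditions} with gradient at most $p$. This is possible because the heat flow maps these initial conditions into a set of small local metric entropy. The estimates can then be applied to the solution itself, whatever its correlation with the noise. A doubling argument transfers them from the Picard iterates to the solution. Symbols with more than two noises are never examined, which is why one proof covers the whole range \eqref{Range}.

The doubling argument is that of Davie \cite{Da08} for rough differential equations. The use of stochastic estimates that are uniform over a class of perturbations is familiar from regularization by noise \cite{Da07,CG}. The fact that the local existence time is insensitive to constant shifts of the solution is the starting point of \cite{ES}; Lemma \ref{LemBase} uses a localized form of it. The exploding system is designed for the purpose, in the spirit of \cite{Tao}.

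We do not treat the dimension $d=2$. Our constants depend on the number of fields, so we obtain the global well-posedness of \eqref{EqMF} for each $n$ but no statement about the limit $n\to\infty$.

\medskip\noindent\textbf{\textit{Organization of this work.}} Section \ref{SecBasics} recalls the local theory and introduces two iterated integrals. They are estimated uniformly over the initial condition in Section \ref{SecUniform}. The effective equation is derived in Section \ref{SecEffective}. Items (a) and (b) of Theorem \ref{ThmMain} are proved in Section \ref{SecGlobal} and Section \ref{SecExplosion}. The Gaussian computations are in Appendix \ref{App}.

\medskip\noindent\textbf{\textit{Notations.}}
\begin{itemize}
\item[--] We write $P_t=e^{t\Delta}$, $G_t$ for its kernel on $\T^d$ and $\overline G_t$ for its kernel on $\R^d$. The space $\R^m$ carries the maximum norm, $\|\cdot\|$ is the supremum norm and $|x-y|$ is the distance on $\T^d$. The implicit constants in $\lesssim$ are deterministic.

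\item[--] A \emph{dyadic interval} is an interval $[k2^{-n},(k+1)2^{-n}]\subset[0,1]$. Its left and right halves are denoted by $I^-$ and $I^+$.

\item[--] The letter $p\geq2$ always denotes a power of $2$. For a continuous function $w$ on $\T^d$ we set
\[
\|w\|_{(p)}:=\max\Big(p^{-1}\|w\|,\ \sup_{|x-y|\leq1/p}|w(x)-w(y)|\Big),\qquad \cW_p:=\{\|w\|_{(p)}\leq4\}.
\]
This norm is contracted by $P_t$, and $\|w\|_{(p)}\leq2\|w\|$. Since $|w(x)-w(y)|\leq(1+p|x-y|)\|w\|_{(p)}$, one has for $t>0$ and $k\geq1$
\begin{equation}\label{Heat1}
\|\nabla^kP_tw\|\lesssim t^{-(k-1)/2}\,(p+t^{-1/2})\,\|w\|_{(p)}.
\end{equation}
One also has, for $0<t\leq1$,
\begin{equation}\label{Heat2}
\|P_tw\|_{(p)}\lesssim p^{-1}t^{-1/2}\|w\|.
\end{equation}

\item[--] We have $d+2s=2+q$, and $s_+:=\max(s,0)<q/2$ because $d\geq3$. We fix $\beta\in(s_+,q/2)$ and set
\[
\nu:=\frac q2-\beta,\qquad\theta:=\frac{\nu a}8,\qquad\zeta:=\frac\theta{16},\qquad\delta_T:=T^{1/2}p^{q/2},\qquad\varrho_T:=(p\sqrt T)^{-\nu}.
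\]
We also fix an irrational $\alpha\in(a-\zeta,a)$, close enough to $a$ to satisfy \eqref{Range}.

\item[--] The function $\chi\in C_c^\infty(\R)$ equals the identity on $[-3,3]$.
\end{itemize}

\section{Basics on the local theory}\label{SecBasics}

We state in Section \ref{SubsecModel} the results on regularity structures that we use. In Section \ref{SubsecIterated} we expand the solution to second order on a time interval of length $p^{-2}$.

\subsection{Noise enhancement and solutions}\label{SubsecModel}

\para{\S1. The model.} We work with the regularity structure of \eqref{Eq} built in \cite{Hai,BHZ}. It has noise symbols $\Xi_j$ of degree $\alpha-2$, monomials $X^k$, and an integration symbol $\cI$ for a truncated heat kernel $\mathsf K$ that is even in space. Let $\xi_\eps$ be the mollification of $\xi$ by an even, smooth, compactly supported kernel, let $Q_\eps$ be its covariance, and let $\mathsf Z^\eps=(\Pi^\eps,\Gamma^\eps)$ be its BPHZ lift.

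The BPHZ theorem states that \emph{$\mathsf Z^\eps$ converges in every $L^r(\Omega)$, $r<\infty$, to an admissible model $\mathsf Z$}. Its hypothesis, for a stationary Gaussian noise, is that every symbol other than a noise has degree larger than $-d/2$. Here this reads $2\alpha-2>-d/2$. See \cite{CH,HS}, and \cite[Theorem 19 and Corollary 20]{BH} together with the remarks there on time-independent noises.

We only need the value of a few components of $\Pi^\eps_z$ at the base point:
\begin{equation}\label{BasePoint}
(\Pi^\eps_z\Xi_j)(z)=\xi^j_\eps(z),\qquad\big(\Pi^\eps_z\,\Xi_i\cI(\Xi_j)\big)(z)=-\mathbf 1_{i=j}C_\eps,\qquad C_\eps:=\iint\mathsf K(t,y)Q_\eps(y)\,dy\,dt.
\end{equation}
The corresponding value is $0$ for $X_k\Xi_j$, $X_k\Xi_i\cI(\Xi_j)$ and $\Xi_i\cI(X_k\Xi_j)$. For the last two symbols this holds because their BPHZ constants vanish, $\mathsf K$ and $Q_\eps$ being even.

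\para{\S2. Modelled distributions.} Fix $\gamma<2$ slightly larger than $2-\alpha$. Let $I=[t_0,t_1]$ have length $T\leq1$. We denote by $\tn\cdot$ the norm of the space $\mathcal D^{\gamma,0}$ of function-like modelled distributions on $I\times\T^d$ with a singularity at time $t_0$ \cite[Definition 6.2]{Hai}. It is a supremum of quantities that involve either one point or two points at parabolic distance at most $\sqrt T$. We write $\cR$ for the reconstruction operator and $\cG$ for the abstract inverse heat operator with zero initial condition at time $t_0$. The symbol $\CZ$ denotes a polynomial function of the norm of $\mathsf Z$ that does not depend on $I$. It may change from line to line, and it has moments of all orders. The following facts are in \cite[Propositions 6.12 and 6.13, Theorem 7.1, Lemma 7.3]{Hai}; see \cite{ES} for explicit constants.
\begin{itemize}
\item[(R1)] One has $\tn{UV}\leq\CZ\tn U\,\tn V$ and $\|\cR U\|\leq\tn U$. The $C^\alpha$ norm of $(\cR U)(t_1,\cdot)$ is at most $\CZ T^{-\alpha/2}\tn U$.
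\item[(R2)] There is an integer $n_0=n_0(\alpha)\geq2$ such that, if $|\Psi|_I$ is the $C^{n_0}$ norm of $\Psi(t,z)$ over $t\in I$ and all $z$, then $\tn{\Psi(U)}\leq\CZ|\Psi|_I(1+\tn U)^{n_0}$. The same bound holds for the norms restricted to $I\times B$, for a ball $B$.
\item[(R3)] One has $\tn{\cG(U\Xi_j)}\leq\CZ T^{\alpha/2}\tn U$ and $\tn{\cG U}\leq\CZ T\|\cR U\|$.
\end{itemize}
All these operations are continuous in the model.

For a continuous $w$ put $\phi_t:=P_{t-t_0}w$ and $\Phi:=\phi\mathbf 1+\nabla\phi\cdot X$, so that $\tn\Phi\lesssim\|w\|$. A \emph{solution of \eqref{Eq} on $I$ started from $w$} is the function $u=\cR U$, where
\[
U=\Phi+\cG\Big(\sum_jF_j(U)\Xi_j+g(U)\Big).
\]
Solutions are unique, they can be restarted and concatenated, and they exist until $\|u_t\|$ becomes infinite \cite[Section 7.3]{Hai}. Before that time they are the limits in probability of the solutions of the renormalized equations driven by $\xi_\eps$ \cite{BCCH}.

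\subsection{Iterated integrals}\label{SubsecIterated}

Let $w$ take its values in $\R^{m'}$, for an arbitrary $m'$. Let $\Psi,\tPsi$ be real-valued elements of $C_b^\infty([0,1]\times\R^{m'})$. We define two functions on $\T^d$ by
\[
Y^j_I[\Psi;w]:=\cR\cG\big(\Psi(\Phi)\Xi_j\big)(t_1),\qquad\YY^{ij}_I[\Psi,\tPsi;w]:=\cR\cG\Big(\Psi(\Phi)\,\cG\big(\tPsi(\Phi)\Xi_j\big)\,\Xi_i\Big)(t_1).
\]
By (R1)--(R3) they depend smoothly on $w\in C(\T^d)$, and for $w\in\cW_p$ and $T\geq p^{-2}$
\begin{equation}\label{Crude}
\|Y^j_I\|_{C^\alpha}\leq\CZ\,p^C|\Psi|_I,\qquad\|\YY^{ij}_I\|_{C^\alpha}\leq\CZ\,p^C|\Psi|_I|\tPsi|_I
\end{equation}
for some constant $C$.

For a real continuous function $\psi$ we write $Y^j_I[\Psi;w\,|\,\psi]$ when $\Psi(\Phi)$ is multiplied by the lift of $P_{t-t_0}\psi$. If $\|\psi\|\leq1$ this is $Y^j_I[\Psi\otimes\chi;(w,\psi)]$, and $(w,\psi)\in\cW_p$ whenever $w\in\cW_p$. The derivatives of $Y$ and $\YY$ with respect to $w$ have the same form. \emph{So an estimate that holds for all $m'$, $\Psi$ and $\tPsi$ extends to these derivatives.}

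Write $f_t=\Psi(t,\phi_t)$ and $\tf_t=\tPsi(t,\phi_t)$. For the smooth model $\mathsf Z^\eps$ one has $(\cR U)(z)=(\Pi^\eps_zU(z))(z)$, so \eqref{BasePoint} gives
\begin{equation}\label{Smooth}
\begin{aligned}
Y^{j,\eps}_I&=\int_IP_{t_1-t}(f_t\,\xi^j_\eps)\,dt,\\
\YY^{ij,\eps}_I&=\int_IP_{t_1-t}\Big(f_t\Big\{\xi^i_\eps\int_{t_0}^tP_{t-r}(\tf_r\,\xi^j_\eps)\,dr-\mathbf 1_{i=j}C_\eps\tf_t\Big\}\Big)dt.
\end{aligned}
\end{equation}
Split these integrals at the midpoint of $I$ and let $\eps\to0$. With $P=P_{T/2}$ we obtain Chen's relations
\begin{equation}\label{Chen}
\begin{aligned}
Y^j_I[\Psi;w]&=PY^j_{I^-}[\Psi;w]+Y^j_{I^+}[\Psi;Pw],\\
\YY^{ij}_I[\Psi,\tPsi;w]&=P\YY^{ij}_{I^-}[\Psi,\tPsi;w]+\YY^{ij}_{I^+}[\Psi,\tPsi;Pw]+Y^i_{I^+}\big[\Psi;Pw\,\big|\,Y^j_{I^-}[\tPsi;w]\big].
\end{aligned}
\end{equation}
The first two terms of the Picard expansion of \eqref{Eq} are, componentwise,
\[
A^1_I[w]:=\sum_jY^j_I[F_j;w],\qquad A^2_I[w]:=\sum_{i,j,b}\YY^{ij}_I[\partial_{z^b}F_i,F_j^b;w].
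\]
When the solution $u$ started from $w$ exists on $I$ we set
\[
R_I[w]:=u_{t_1}-P_Tw-A^1_I[w]-A^2_I[w].
\]
We write $\|F\|_I$ for the largest $C^{n_0+2}(I\times\R^m)$ norm of the $F_j$.

\begin{lem}\label{LemBase}
Let $T=p^{-2}$ and $w\in\cW_p$. Then
\[
\|Y^j_I[\Psi;w]\|\leq\CZ\,p^{-\alpha}|\Psi|_I,\qquad\|\YY^{ij}_I[\Psi,\tPsi;w]\|\leq\CZ\,p^{-2\alpha}|\Psi|_I|\tPsi|_I.
\]
For a suitable $\CZ$ the following also holds. If $\mu\geq\CZ\,p^{-\alpha}\|F\|_I$ and $\mu+\CZ T\leq1$, then the solution started from $w$ exists on $I$ and
\[
\sup_{t\in I}\|u_t-\phi_t\|\leq\mu+\CZ T,\qquad\|R_I[w]\|\leq\mu^3+\CZ T.
\]
\end{lem}

\begin{proof}
For $t\in I$ we have $p\leq(t-t_0)^{-1/2}$, so \eqref{Heat1} gives $\|\nabla^k\phi_t\|\lesssim(t-t_0)^{-k/2}$ for $k\geq1$. Moreover $|\phi-w(x)|\lesssim1$ on $I\times B(x,2\sqrt T)$. Hence $\Phi-w(x)\mathbf 1$ has a bounded norm on this cylinder. Apply (R2) there to the function $\Psi(t,w(x)+\cdot)$, which has the same norm as $\Psi$, and take the supremum over $x$. This gives
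\begin{equation}\label{Comp}
\tn{\Psi(\Phi+V)}\leq\CZ|\Psi|_I\qquad\text{whenever }\tn V\leq1.
\end{equation}
The first two bounds follow from (R1) and (R3).

Taylor's formula with integral remainder holds for modelled distributions, as a pointwise algebraic identity. Combine it with \eqref{Comp}, (R1) and (R3). We find $\mu_0=\CZ p^{-\alpha}\|F\|_I$ and $\tau_0=\CZ T$ such that the map
\[
V\mapsto\cG\Big(\sum_jF_j(\Phi+V)\Xi_j+g(\Phi+V)\Big)
\]
has norm and Lipschitz constant at most $\mu_0+\tau_0$ on the unit ball. If $\mu_0+\tau_0\leq1/2$ it has a fixed point $V$, with $\tn V\leq\mu_0+\tau_0$. Set $V_1=\sum_j\cG(F_j(\Phi)\Xi_j)$ and $V_2=\sum_i\cG(DF_i(\Phi)V_1\Xi_i)$. Taylor's formula at orders one and two gives
\[
\tn{V-V_1}\leq\mu_0\tn V+\tau_0,\qquad\tn{V-V_1-V_2}\leq\mu_0\big(\tn{V-V_1}+\tn V^2\big)+\tau_0\lesssim\mu_0^3+\tau_0.
\]
Since $R_I[w]=\cR(V-V_1-V_2)(t_1)$, it remains to enlarge $\CZ$.
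\end{proof}

\section{Estimates uniform over the initial condition}\label{SecUniform}

We now estimate $Y_I$ and $\YY_I$ on intervals much longer than $p^{-2}$. The leading part of $\YY^{jj}_I$ is the deterministic function
\[
\cH_I[\Psi,\tPsi;w]:=\int_IP_{t_1-t}\Big(\Psi(t,\phi_t)\,h_{\tPsi}(t,\phi_t,\nabla\phi_t)\Big)dt.
\]
The numerator in \eqref{Defh} is at most a multiple of $\min(1,|\Sigma|^2|y|^2)$, so $|h_{\tPsi}|\lesssim|\tPsi|_I|\Sigma|^q$. Since $q<2$, the bound \eqref{Heat1} gives for $T\geq p^{-2}$
\begin{equation}\label{BoundH}
\|\cH_I[\Psi,\tPsi;w]\|\lesssim|\Psi|_I|\tPsi|_I\,Tp^q\,\|w\|_{(p)}^q.
\end{equation}
Recall that $Tp^q=\delta_T^2$. Also $\cH_I[w]=P_{T/2}\cH_{I^-}[w]+\cH_{I^+}[P_{T/2}w]$.

\begin{prop}\label{PropUniform}
Fix $\Psi$ and $\tPsi$. There is a random variable $K$ with moments of all orders such that, almost surely, for every $p$, every dyadic interval $I$ of length $T\geq p^{-2}$ and every $w\in\cW_p$,
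\begin{align}
\|Y^j_I[\Psi;w]\|&\leq K\,|\Psi|_I\,p^\zeta\,\delta_T\varrho_T,\label{UnifY}\\
\big\|\YY^{ij}_I[\Psi,\tPsi;w]-\mathbf 1_{i=j}\cH_I[\Psi,\tPsi;w]\big\|&\leq K\,|\Psi|_I|\tPsi|_I\,p^{2\zeta}\,\delta_T^2\varrho_T.\label{UnifYY}
\end{align}
\end{prop}

The proof starts from estimates for a fixed initial condition. Fix an integer $N\geq4d/\zeta$, a point $x\in\T^d$ and an interval $I$ with $p^{-2}\leq T\leq1$. For smooth deterministic functions $f$ on $I\times\T^d$ set
\[
\omega(y):=\Big(1+\frac{|y-x|}{\sqrt T}\Big)^N,\qquad\|f\|_*:=\sup_{t\in I,\,y\in\T^d}\frac{|f_t(y)|+p^{-1}|\nabla f_t(y)|}{\omega(y)}.
\]
Let $W^j(f)$ be the Wiener integral against $\xi^j$ of the kernel $\int_IG_{t_1-t}(x-y)f_t(y)\,dt$. Let $W^{ij}(f,\tf)$ be the double Wiener integral against $\xi^i(y)\xi^j(y')$ of the kernel
\[
\iint_{t_0<r<t<t_1}G_{t_1-t}(x-y)\,f_t(y)\,G_{t-r}(y-y')\,\tf_r(y')\,dr\,dt.
\]
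The next lemma is proved in Appendix \ref{App}.

\begin{lem}\label{LemGauss}
Uniformly in $p$, $I$ and $x$, the following hold.
\begin{itemize}
\item[(i)] $\|W^j(f)\|_{L^2(\Omega)}\lesssim\delta_T\varrho_T\|f\|_*$ and $\|W^{ij}(f,\tf)\|_{L^2(\Omega)}\lesssim(\delta_T\varrho_T)^2\|f\|_*\|\tf\|_*$.
\item[(ii)] Let $w\in\cW_p$ be deterministic. Put $f^w_t=\Psi(t,P_{T+t-t_0}w)$ and $\tf^w_t=\tPsi(t,P_{T+t-t_0}w)$. Then, almost surely, $Y^j_I[\Psi;P_Tw](x)=W^j(f^w)$ and
\[
\Big|\big(\YY^{ij}_I-\mathbf 1_{i=j}\cH_I\big)[\Psi,\tPsi;P_Tw](x)-W^{ij}(f^w,\tf^w)\Big|\lesssim|\Psi|_I|\tPsi|_I\,\delta_T^2\varrho_T.
\]
\end{itemize}
\end{lem}

\begin{proof}[Proof of Proposition \ref{PropUniform}]
We first treat the smoothed initial conditions $P_Tw$.

\para{Step 1. Chaining at a fixed point.} Fix $p,I,x$ and normalize $|\Psi|_I=|\tPsi|_I=1$. Equip $\cW_p$ with the pseudometric
\[
\mathsf d(w,w'):=\min\big(1,\|\omega^{-1}P_{T/2}(w-w')\|\big).
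\]
By \eqref{Heat1} we have $\|\nabla P_{T+t-t_0}w\|\lesssim p$, so $\|f^w\|_*\lesssim1$. For $T/2\leq\tau\leq2T$ and any function $\psi$, the Gaussian decay of the heat kernel gives $|P_\tau\psi|+\sqrt T|\nabla P_\tau\psi|\lesssim\omega\,\|\omega^{-1}\psi\|$. Since $T^{-1/2}\leq p$, it follows that
\[
\|f^w-f^{w'}\|_*\lesssim\mathsf d(w,w'),
\]
and likewise for $\tf$.

We bound the covering number $\mathcal N(r)$ of $(\cW_p,\mathsf d)$ at scale $r\leq1$. The function $y\mapsto(P_{T/2}w)(x+\sqrt Ty)$ has $C^N(\R^d)$ norm at most $Cp$. After division by $\omega$ it is smaller than $r$ outside a ball of radius $\rho\asymp(p/r)^{1/N}$. On this ball we use the Kolmogorov--Tikhomirov bound \cite[Theorem 2.7.1]{VW}: the unit ball of $C^N$ on a ball of radius $\rho\geq1$ has entropy $\lesssim\rho^d\,r'^{-d/N}$ at uniform distance $r'$. With $r'\asymp r/p$ we get
\[
\log\mathcal N(r)\lesssim(p/r)^{2d/N}.
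\]
On the first two Wiener chaoses the exponential Orlicz norm $\|\cdot\|_{\psi_1}$ is controlled by the $L^2$ norm. So Lemma \ref{LemGauss}(i) bounds the increments of $W^j(f^w)$ and $W^{ij}(f^w,\tf^w)$ in this norm by a multiple of $\mathsf d$. Dudley's inequality \cite[Corollary 2.2.5]{VW} bounds the $\psi_1$ norm of a supremum by $\int_0^1\log(1+\mathcal N(r))\,dr\lesssim p^{\zeta/2}$. Thus
\[
\Big\|\sup_w|W^j(f^w)|\Big\|_{\psi_1}\lesssim p^{\zeta/2}\delta_T\varrho_T,\qquad\Big\|\sup_w|W^{ij}(f^w,\tf^w)|\Big\|_{\psi_1}\lesssim p^{\zeta/2}(\delta_T\varrho_T)^2,
\]
where $w$ runs over a countable subset of $\cW_p$ that is dense for the supremum norm. The functions $Y_I$, $\YY_I$ and $\cH_I$, evaluated at $P_Tw$, are continuous in $w$. By Lemma \ref{LemGauss}(ii), the suprema over all of $\cW_p$ of
\[
\frac{|Y^j_I[\Psi;P_Tw](x)|}{\delta_T\varrho_T}\qquad\text{and}\qquad\frac{|(\YY^{ij}_I-\mathbf 1_{i=j}\cH_I)[\Psi,\tPsi;P_Tw](x)|}{\delta_T^2\varrho_T}
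\]
therefore have $\psi_1$ norm $\lesssim p^{\zeta/2}$.

\para{Step 2. Union bound.} Let $x$ range over a grid of mesh $p^{-C'}$. For each $p$ there are polynomially many pairs $(I,x)$. Divide the above suprema by $p^\zeta$ and sum their moments of a high order over $x$, $I$ and the powers of two $p$. The sum converges, so the overall supremum has moments of all orders. We pass from the grid to all of $\T^d$ by taking $C'$ large. This uses \eqref{Crude}, the bound $\|\nabla\cH_I[\Psi,\tPsi;P_Tw]\|\lesssim p^q$, and the fact that $\delta_T\varrho_T$ and $\delta_T^2\varrho_T$ are at least $p^{-2}$. This proves \eqref{UnifY} and \eqref{UnifYY} with $P_Tw$ in place of $w$.

\para{Step 3. General initial conditions.} In \eqref{Chen} the interval $I^+$ has length $T/2$ and its initial condition is $P_{T/2}w$, so Step 2 applies to it. Iterate \eqref{Chen} on the left halves until their length is $p^{-2}$. At that length $\delta=p^{-a}$ and $\varrho=1$, and $p^{-\alpha}\leq p^{\zeta-a}$. So the required bounds hold there by Lemma \ref{LemBase} and \eqref{BoundH}. Since $\delta_T\varrho_T$ is proportional to a positive power of $T$, the contributions of the successive right halves form a geometric series. This proves \eqref{UnifY}.

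The same iteration proves \eqref{UnifYY}. Indeed the additional term in \eqref{Chen} is at most $K^2|\Psi|_I|\tPsi|_Ip^{2\zeta}(\delta_T\varrho_T)^2$ after enlarging $K$, by \eqref{UnifY} applied to $\tPsi$ and to $\Psi\otimes\chi$.
\end{proof}

\section{The effective equation}\label{SecEffective}

We can now make \S1 of the introduction precise. Recall from \eqref{DefH} the definition of $H$, and recall that $\theta>0$ depends only on $d$ and $a$. The parameter $\kappa$ below allows us to exploit the smallness of $F$ on a given time interval.

\begin{thm}\label{ThmEffective}
Fix $F$ and $g$. There is a random variable $p_*$ with moments of all orders such that the following holds almost surely. Let $p\geq p_*$, let $I=[t_0,t_1]$ be a dyadic interval of length $T$, and let $\kappa$ satisfy
\begin{equation}\label{Conditions}
\max\big(\|F\|_I,\,p^{-q/4}\big)\leq\kappa\leq1+\|F\|_{[0,1]},\qquad p^{-4\theta}\leq\kappa^2Tp^q\leq p^{-2\theta}.
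\end{equation}
Then $T\geq p^{-2}$, and for every $w$ with $\|w\|_{(p)}\leq2$ the solution $u$ started from $w$ at time $t_0$ exists on $I$. With $\phi_t=P_{t-t_0}w$, it satisfies $\sup_{t\in I}\|u_t-\phi_t\|\leq1$ and
\begin{equation}\label{Effective}
\Big\|u_{t_1}-P_Tw-\int_IP_{t_1-t}H(t,\phi_t,\nabla\phi_t)\,dt\Big\|\leq\kappa^2\,T\,p^{\,q-\theta/2}.
\end{equation}
\end{thm}

\begin{proof}
Write $\cH_I[w]$ for the integral in \eqref{Effective}. It equals $\sum_{j,b}\cH_I[\partial_{z^b}F_j,F_j^b;w]$.

\para{Step 1. Bounds on the first two Picard iterates.} Apply Proposition \ref{PropUniform} to the finitely many functions involved in $A^1$, in $A^2$ and in their derivatives, and use \eqref{BoundH}. We find $K\geq2$, with moments of all orders, with the following property. Put
\[
\lambda_\tau:=K\kappa\,p^\zeta\delta_\tau.
\]
For every dyadic $J\subset I$ of length $\tau\geq p^{-2}$ and every $w\in\cW_p$,
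\begin{equation}\label{Coeffs}
\max_{k\leq2}\|D^kA^1_J[w]\|\leq\lambda_\tau\varrho_\tau,\qquad\max_{k\leq1}\|D^kA^2_J[w]\|\leq\lambda_\tau^2,\qquad\|A^2_J[w]-\cH_J[w]\|\leq\lambda_\tau^2\varrho_\tau.
\end{equation}
Here derivatives are measured in the operator norms of $C(\T^d)$. We also take $K$ larger than the constant $\CZ$ of Lemma \ref{LemBase}.

Set $\delta:=\kappa\delta_T\in[p^{-2\theta},p^{-\theta}]$, so that $\lambda_T=Kp^\zeta\delta$ and $p\sqrt T=\delta p^a/\kappa$. We take for $p_*$ a large constant times a large power of $K$. Then for $p\geq p_*$
\begin{equation}\label{Small}
30\,\lambda_T\log_2p\leq1,\qquad p\sqrt T\geq p^{a/2}.
\end{equation}
For a dyadic length $\tau\in[p^{-2},T]$ define
\[
n_\tau:=1+\log_2(p^2\tau),\qquad E_\tau:=5n_\tau\lambda_\tau^3+K\tau,\qquad S_\tau:=\sum_{p^{-2}\leq\tau'<\tau}\lambda_{\tau'},
\]
where the sum runs over dyadic lengths. We have $n_\tau\leq3\log_2p$. Also $\lambda_\tau^2\geq K^2\tau$, because $\kappa^2p^q\geq1$. Hence \eqref{Small} gives
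\[
E_\tau\leq\lambda_\tau^2,\qquad S_\tau+\lambda_\tau\leq4\lambda_T\leq\tfrac13.
\]

\para{Step 2. Doubling the time step.} We claim the following for every dyadic $J\subset I$ of length $\tau\geq p^{-2}$. If $\|w\|_{(p)}\leq4-6S_\tau$, then the solution started from $w$ exists on $J$, it stays within distance $3(S_\tau+\lambda_\tau)$ of the heat flow of $w$, and $\|R_J[w]\|\leq E_\tau$.

For $\tau=p^{-2}$ this is Lemma \ref{LemBase} with $\mu=\lambda_\tau$. Assume the claim for $\tau$. Let $J$ have length $2\tau$ and let $\|w\|_{(p)}\leq4-6S_{2\tau}$. Write $P=P_\tau$ and $\lambda=\lambda_\tau$. At the midpoint of $J$ the solution equals $w'=Pw+\psi$, where
\[
\psi=A^1_{J^-}[w]+A^2_{J^-}[w]+R_{J^-}[w],\qquad\|\psi\|\leq3\lambda,\qquad\|\psi-A^1_{J^-}[w]\|\leq2\lambda^2.
\]
So $\|w'\|_{(p)}\leq\|w\|_{(p)}+6\lambda\leq4-6S_\tau$, and the claim applies to $J^+$ and $w'$. The solution therefore exists on $J$, and its distance to the heat flow of $w$ is at most $3(S_\tau+\lambda)+3\lambda\leq3(S_{2\tau}+\lambda_{2\tau})$. Chen's relations \eqref{Chen} give
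\begin{align*}
R_J[w]={}&PR_{J^-}[w]+R_{J^+}[w']+\Big(A^2_{J^+}[w']-A^2_{J^+}[Pw]\Big)\\
&+\Big(A^1_{J^+}[w']-A^1_{J^+}[Pw]-DA^1_{J^+}[Pw]\,A^1_{J^-}[w]\Big).
\end{align*}
The segment from $Pw$ to $w'$ lies in $\cW_p$. By \eqref{Coeffs} the first bracket is at most $3\lambda^3$ and the second is at most $2\lambda^3+\frac92\lambda^3$. Since $\lambda_{2\tau}^3\geq2\lambda^3$, we get
\[
\|R_J[w]\|\leq2E_\tau+10\lambda^3\leq E_{2\tau}.
\]
This proves the claim.

\para{Step 3. Conclusion.} Apply the claim with $J=I$, noting that $4-6S_T\geq2$ and $3(S_T+\lambda_T)\leq1$. By \eqref{Coeffs} the left hand side of \eqref{Effective} is at most $2\lambda_T\varrho_T+E_T$. By \eqref{Small} we have $\varrho_T\leq p^{-\nu a/2}=p^{-4\theta}\leq\delta^2$. Also $T=\delta^2/(\kappa^2p^q)\leq\delta^2p^{-q/2}\leq\delta^2p^{-\theta}$. Therefore
\[
2\lambda_T\varrho_T+E_T\lesssim K^3p^{4\zeta}\delta^3+K\delta^2p^{-\theta}\lesssim K^3p^{-3\theta/4}\delta^2.
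\]
After enlarging $p_*$ this is at most $\delta^2p^{-\theta/2}$, which is \eqref{Effective}.
\end{proof}

\section{Global well-posedness for \texorpdfstring{$a\geq1/2$}{a at least 1/2}}\label{SecGlobal}

In this section $q\leq1$, so the effective nonlinearity grows at most linearly. The endpoint $q=1$ can be reached because the constant in \eqref{BoundH} is deterministic and carries no factor $p^\zeta$.

\begin{thm}\label{ThmGlobal}
Assume $a\geq1/2$. Almost surely, for every continuous $u_0$, the solution of \eqref{Eq} exists on $[0,\infty)$. For $0<b<1$ and $u_0\in C^b$ it satisfies
\[
\sup_{t\leq1}\|u_t\|\lesssim p_*+\|u_0\|_{C^b}^{1/b}.
\]
The same bound holds for $b=1$ with the Lipschitz norm of $u_0$.
\end{thm}

\begin{proof}
Let $\Lambda\geq1$ be a deterministic constant, chosen below. Since $\|u_0\|_{(p)}\to0$ as $p\to\infty$, we can pick $p\geq p_*$, larger than a constant depending on $\Lambda$, with $\|u_0\|_{(p)}\leq\frac12e^{-\Lambda}$. For $u_0\in C^b$ we can take $p\lesssim p_*+\|u_0\|_{C^b}^{1/b}$. Set $\kappa=1+\|F\|_{[0,1]}$, pick a dyadic length $T$ satisfying \eqref{Conditions}, and put $t_k=kT$. We show by induction that, for $t_k\leq1$, the solution exists up to time $t_k$ and
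\begin{equation}\label{Ind}
\|u_{t_k}\|_{(p)}\leq y_k:=e^{\Lambda(t_k-1)}.
\end{equation}

Assume this for all $j<k$. Theorem \ref{ThmEffective} applies on each interval $[t_j,t_{j+1}]$ with $j<k$. By \eqref{BoundH}, the increment $\psi_j:=u_{t_{j+1}}-P_Tu_{t_j}$ satisfies
\[
\|\psi_j\|\lesssim T\big((py_j)^q+p^{q-\theta/2}\big)\lesssim T(py_j)^q.
\]
The last step uses that $p$ is large compared with $e^\Lambda$, and the implicit constants do not depend on $\Lambda$. As $q\leq1$ and $1\leq py_j\leq p$, we have both $\|\psi_j\|\lesssim Tpy_j$ and $\|\psi_j\|\lesssim p^{-2\theta}$. Write
\[
u_{t_k}=P_{t_k}u_0+\psi_{k-1}+\sum_{i=1}^{k-1}P_{iT}\psi_{k-1-i}.
\]
By \eqref{Heat2},
\[
\|u_{t_k}\|_{(p)}\leq\tfrac12e^{-\Lambda}+Cp^{-2\theta}+Cy_k\sum_{i\geq1}T(iT)^{-1/2}e^{-\Lambda iT}\leq\tfrac12y_k+Cp^{-2\theta}+C'\Lambda^{-1/2}y_k.
\]
Choose $\Lambda$ so that $C'\Lambda^{-1/2}\leq1/4$, and then $p$ so that $Cp^{-2\theta}\leq e^{-\Lambda}/4$. This gives \eqref{Ind}.

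So the solution exists on $[0,1]$ and $\sup_{t\leq1}\|u_t\|\leq p+1$. The exceptional null set does not depend on $u_0$. We can therefore restart at time $1$ with the time-shifted coefficients, and iterate.
\end{proof}

For white noise on $\T^3$ one has $H=0$, and the proof gives the sublinear bound $\sup_{t\leq1}\|u_t-P_tu_0\|\lesssim p^{1-\theta/2}$. We record the consequence for the mean field systems of the introduction.

\begin{cor}
Let the $\xi^i$ be independent white noises on $\T^3$. Let
\[
f(u,\mu)(x)=\int\mathsf f\big(u(x),v_1(x),\dots,v_k(x)\big)\,\mu(dv_1)\cdots\mu(dv_k)
\]
with $\mathsf f\in C_b^\infty(\R^{k+1})$, and let $g$ be of the same form. For every $n$ the system \eqref{EqMF} is almost surely globally well-posed. For deterministic H\"older initial conditions, $\sup_{t\leq1}\|u^i_t\|$ has moments of all orders.
\end{cor}

\begin{proof}
Both $f(u^i,\mu^n)$ and $g(u^i,\mu^n)$ are $C_b^\infty$ functions of $(u^1(x),\dots,u^n(x))$, so Theorem \ref{ThmGlobal} applies.
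\end{proof}

\section{Explosion for \texorpdfstring{$a<1/2$}{a below 1/2}}\label{SecExplosion}

We now assume $a<1/2$. Then $q>1$. Moreover $s>0$ if $d=3$ and $s<0$ if $d\geq4$, so $\mathsf c\neq0$. We choose $F$ so that $H$ acts as a restoring force towards a prescribed exploding profile. The strength of the force on each field is supplied by the gradients of the other fields.

\subsection{The system}

Set $\eta:=\min(\theta,q-1)/4$. For $t<1$ and $b\in\{1,2,3\}$ define
\[
L(t):=\frac1{1-t},\qquad M(t):=e^{L(t)},\qquad\mathsf k(t):=M(t)^{-(q-1-\eta)/2},\qquad\varphi^b(x):=\cos\Big(x_1-\frac{2\pi b}3\Big).
\]
The unknown is $\mathsf u=(u^1,u^2,u^3,v^1,v^2)$, and $e_1,e_2,e_3$ are the first three basis vectors of $\R^5$. If $\Psi(z)$ is $\cos z^b$ or $\sin z^b$, then \eqref{Defh} gives
\begin{equation}\label{hTrig}
h_\Psi(z,\Sigma)=\mathsf c'\,|\Sigma^b|^q\,\Psi(z),\qquad\mathsf c':=-\mathsf c\int_{\R^d}\frac{1-\cos y_1}{|y|^{d+q}}\,dy\neq0,
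\end{equation}
where $|\Sigma^b|$ is the Euclidean norm of the row $b$ of $\Sigma$. For $b,c\in\{1,2,3\}$ put
\[
\mathsf b^c(t,\mathsf u):=\operatorname{sgn}(\mathsf c')\Big\{\chi\Big(e^t\big(v^1\cos\tfrac{2\pi c}3+v^2\sin\tfrac{2\pi c}3\big)\Big)-\chi\Big(\frac{u^c}{M(t)}\Big)\Big\},\qquad B_b:=\sum_{c\neq b}\mathsf b^ce_c.
\]
The six noises are indexed by the pairs $(b,1)$ and $(b,2)$, with coefficients
\begin{equation}\label{DefF}
F_{b,1}:=\mathsf k(t)\big(\cos(u^b)\,e_b+\sin(u^b)\,B_b\big),\qquad F_{b,2}:=\mathsf k(t)\big(-\sin(u^b)\,e_b+\cos(u^b)\,B_b\big).
\end{equation}
For $0\leq t<1$ their derivatives of order $n$ are $O(\mathsf kL^{2n})$, and their derivatives in $\mathsf u$ alone are $O(\mathsf k)$. Extended by $0$ for $t\geq1$, they belong to $C_b^\infty(\R\times\R^5)$.

Let us compute $H$. The last two components of $F$ vanish. In \eqref{DefH} we first differentiate $F_{b,1}$ and $F_{b,2}$ in $u^b$, on which $B_b$ does not depend. By \eqref{hTrig} the contribution is
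\[
\mathsf c'\,\mathsf k\,|\Sigma^b|^q\big(\cos(u^b)\,\partial_{u^b}F_{b,1}-\sin(u^b)\,\partial_{u^b}F_{b,2}\big)=\mathsf c'\,\mathsf k^2\,|\Sigma^b|^qB_b.
\]
Their derivatives in $u^c$, for $c\neq b$, are $O(\mathsf k/M)$. Hence, for $c\in\{1,2,3\}$,
\begin{equation}\label{HExample}
H^c(t,\mathsf u,\Sigma)=\mathsf c'\,\mathsf k^2\,\mathsf b^c(t,\mathsf u)\sum_{b\in\{1,2,3\}\setminus\{c\}}|\Sigma^b|^q+O\big(\mathsf k^2M^{-1}|\Sigma|^q\big).
\end{equation}

\subsection{Following the exploding profile}

\begin{thm}\label{ThmExplosion}
Assume $a<1/2$. Let $F$ be given by \eqref{DefF} and let $g$ be any drift whose last two components vanish. There is a deterministic $n_1$ with the following property. Let $n\geq n_1$ and $t_0=1-2^{-n}$. Almost surely on the event $\{p_*\leq M(t_0)\}$, the solution started at time $t_0$ from
\[
\big(M(t_0)\varphi,\ e^{-t_0}\cos x_1,\ e^{-t_0}\sin x_1\big)
\]
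exists on $[t_0,1)$, and its first three components $u$ satisfy
\[
\|u_t-M(t)\varphi\|\lesssim M(t)^{1-\eta}L(t)^2\qquad(t_0\leq t<1).
\]
In particular $\|u_t\|\to\infty$ as $t\uparrow1$.
\end{thm}

Item (b) of Theorem \ref{ThmMain} follows. Take $g=0$ in Theorem \ref{ThmExplosion} and replace the explicit time variable by a sixth field, which solves $(\partial_t-\Delta)\tau=1$ with initial value $t_0$.

\begin{proof}
The last two fields solve the heat equation, so $v_t=e^{-t}(\cos x_1,\sin x_1)$. Wherever $|u^c|\leq3M(t)$ we therefore have
\begin{equation}\label{Feedback}
\mathsf c'\,\mathsf b^c=|\mathsf c'|\,\frac{M(t)\varphi^c-u^c}{M(t)}.
\end{equation}

\para{Step 1. The time grid.} Given $t_k$, write $M_k=M(t_k)$ and $L_k=L(t_k)$. Let $p_k$ be the power of $2$ in $[M_k,2M_k)$. Let $T_k$ be the largest power of $2$ not exceeding $p_k^{-1-2\eta-3\theta}$, and set $t_{k+1}=t_k+T_k$. For $n$ large we have $T_k\leq e^{-L_k}\ll(1-t_k)^2$. Hence $t_{k+1}<1$, $M_{k+1}\leq2M_k$, $T_k\lesssim T_{k+1}\leq T_k$, and $t_k\uparrow1$. Since the $T_k$ are non-increasing and $t_0$ is a multiple of $T_0$, each $I_k=[t_k,t_{k+1}]$ is a dyadic interval.

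The conditions \eqref{Conditions} hold on $I_k$ with $p=p_k$ and $\kappa^2=p_k^{1+2\eta-q}$. Indeed $\kappa/\mathsf k(t_k)\asymp p_k^{\eta/2}$, which exceeds any power of $L_k$. As $\eta\leq\theta/4$, the right hand side of \eqref{Effective} is then at most $T_kp_k$.

Put $\mathsf e_k:=u_{t_k}-M_k\varphi$, so $\mathsf e_0=0$. We prove by induction that the solution exists up to time $t_k$ and that
\begin{equation}\label{IndExp}
\|\mathsf e_k\|\leq C_1M_k^{1-\eta}L_k^2,\qquad\|\mathsf e_k\|_{(p_k)}\leq\epsilon_1,
\end{equation}
for a large constant $C_1$ and a small constant $\epsilon_1\leq1/2$. Assume \eqref{IndExp} up to index $k$. Then $\|\mathsf u_{t_k}\|_{(p_k)}\leq2$, so Theorem \ref{ThmEffective} applies on $I_k$.

\para{Step 2. The supremum norm.} Drop the index $k$ from $T,M,L,p$. For $0\leq t\leq T$ let $\phi_t:=P_tu_{t_k}=e^{-t}M\varphi+P_t\mathsf e_k$, and note that $\|\phi_t\|\leq2M$. Set
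\[
\Gamma^c_t:=|\mathsf c'|\,\frac{\mathsf k(t_k+t)^2}{M(t_k+t)}\sum_{b\neq c}|\nabla\phi^b_t|^q\geq0.
\]
We have $\mathsf k^2M^{q-1}=M^\eta$, so \eqref{Heat1} gives $\int_0^T\|\Gamma_t^c\|\,dt\lesssim TM^\eta$, which is small. For a lower bound, note that at every point at least one of the two gradients $\nabla\varphi^b$, $b\neq c$, has norm at least $1/2$. For $t\geq T/2$ we have $\|\nabla P_t\mathsf e_k\|\lesssim\epsilon_1M$ by \eqref{Heat1}. Fixing $\epsilon_1$ small, we get $c_1>0$ such that
\[
\Gamma^c_t\geq2c_1M^\eta\qquad\text{on }[T/2,T]\times\T^d.
\]
Insert \eqref{HExample} and \eqref{Feedback} in \eqref{Effective}, and use $|M(t_k+t)-e^{-t}M|\lesssim TML^2$. We obtain
\begin{equation}\label{ErrorEq}
\mathsf e^c_{k+1}=P_T\mathsf e^c_k-\int_0^TP_{T-t}\big(\Gamma^c_t\,P_t\mathsf e^c_k\big)\,dt+r^c_k,\qquad\|r_k\|\leq C_0\,TML^2,
\end{equation}
where $C_0$ does not depend on $C_1$.

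Let $\mathcal B$ be a Brownian motion with generator $\Delta$ started at $x$. By the Markov property, the first two terms in \eqref{ErrorEq} sum at $x$ to
\[
\mathbf E\Big[\Big(1-\int_0^T\Gamma^c_t(\mathcal B_{T-t})\,dt\Big)\,\mathsf e^c_k(\mathcal B_T)\Big].
\]
The factor in parentheses lies in $[0,1-c_1TM^\eta]$. Thus
\[
\|\mathsf e_{k+1}\|\leq(1-c_1TM^\eta)\|\mathsf e_k\|+C_0TML^2.
\]
With $C_1:=C_0/c_1$ this gives the first bound in \eqref{IndExp} at index $k+1$. We also get from \eqref{ErrorEq} that
\begin{equation}\label{Increments}
\psi_j:=\mathsf e_{j+1}-P_{T_j}\mathsf e_j\quad\text{satisfies}\quad\|\psi_j\|\lesssim T_jM_jL_j^2\qquad(j\leq k).
\end{equation}

\para{Step 3. The oscillation.} Now write $t,M,L,p$ for $t_{k+1},M_{k+1},L_{k+1},p_{k+1}$, and set $\tau=M^{-\eta}$. Let $i$ be the largest index with $t_i\leq t-\tau$, or $i=0$ if there is none. Then
\[
\mathsf e_{k+1}=P_{t-t_i}\mathsf e_i+\psi_k+\sum_{j=i}^{k-1}P_{t-t_{j+1}}\psi_j.
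\]
We estimate the three terms in the norm $\|\cdot\|_{(p)}$. The first vanishes if $i=0$. Otherwise \eqref{Heat2} bounds it by a multiple of $p^{-1}\tau^{-1/2}M^{1-\eta}L^2\leq M^{-\eta/2}L^2$. The second is $\lesssim T_kML^2\lesssim M^{-\eta}L^2$.

For $j\leq k-1$ we have $T_j\lesssim T_{j+1}$, hence $t-t_j\lesssim t-t_{j+1}$. If the sum is not empty this gives $t-t_i\lesssim t-t_{i+1}<\tau$. By \eqref{Heat2} and \eqref{Increments} the sum is then at most a multiple of
\[
p^{-1}ML^2\int_{t_i}^t(t-r)^{-1/2}\,dr\lesssim L^2\tau^{1/2}=M^{-\eta/2}L^2.
\]
So $\|\mathsf e_{k+1}\|_{(p)}\lesssim M^{-\eta/2}L^2$, which is at most $\epsilon_1$ for $n$ large. This completes the induction.

Between two grid times the solution stays within distance $1$ of $\phi$, by Theorem \ref{ThmEffective}. The stated estimate follows from \eqref{IndExp}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{LemGauss}}\label{App}

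We translate time so that $I=[0,T]$. Recall that $p^{-2}\leq T\leq1$.

\subsection{The variances}

The variance of a Wiener integral is at most a multiple of the squared $H^s$ norm of its kernel. For a double integral the same holds with the $H^s\otimes H^s$ norm. For $\tau\leq T$ and any fixed power $N'$ we have
\[
\Big(1+\frac{|y|}{\sqrt T}\Big)^{N'}\big(G_\tau(y)+\sqrt\tau\,|\nabla G_\tau(y)|\big)\lesssim G_{2\tau}(y).
\]
Also $\omega(y')\leq\omega(y)(1+|y-y'|/\sqrt T)^N$. Take $\|f\|_*=\|\tf\|_*=1$ and put $\tau_1=T-t$, $\tau_2=t-r$. The integrands of the two kernels are then bounded by multiples of
\[
G_{2\tau_1}(x-y)\qquad\text{and}\qquad G_{2\tau_1}(x-y)\,G_{2\tau_2}(y-y').
\]
Their gradients satisfy the same bounds with the extra factors $p+\tau_1^{-1/2}$ and $p+\tau_1^{-1/2}+\tau_2^{-1/2}$ respectively.

\para{Case $s\leq0$.} Let $1/\rho=1/2-s/d$, so that $1<\rho\leq2$ and $L^\rho\subset H^s$. Applying this embedding in each variable, with Minkowski's inequality in between, gives $L^\rho(\T^{2d})\subset H^s\otimes H^s$. We have $\|G_{2\tau}\|_{L^\rho}\lesssim\tau^{-1+a/2}$. After integration in time, the two kernels have norms $\lesssim T^{a/2}$ and $\lesssim T^a$.

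\para{Case $s>0$.} By \eqref{Range} we then have $d=3$ and $s<1/4$. Interpolate between $L^2$ and $H^1$, and use $H^{2s}(\T^6)\subset H^s\otimes H^s$. The two kernels have norms bounded by multiples of
\[
\int_0^T\tau_1^{-3/4}\big(p^s+\tau_1^{-s/2}\big)d\tau_1\lesssim T^{1/4}p^s
\]
and
\[
\int_0^T\!\!\int_0^T(\tau_1\tau_2)^{-3/4}\big(p^{2s}+\tau_1^{-s}+\tau_2^{-s}\big)d\tau_1d\tau_2\lesssim T^{1/2}p^{2s}.
\]

In both cases the bounds are $T^{a/2}(p\sqrt T)^{s_+}$ and its square. Since $\delta_T=T^{a/2}(p\sqrt T)^{q/2}$ and $s_+\leq q/2-\nu$, this proves (i).

\subsection{The expectation}\label{AppMean}

By Poisson's summation formula, $Q$ is smooth away from the origin and differs near it by a smooth function from the inverse Fourier transform of $|k|^{2s}$ on $\R^d$. So on $[-\pi,\pi]^d\setminus\{0\}$
\[
Q(y)=\mathsf c_s|y|^{-2-q}+O(1),\qquad\mathsf c_s:=\frac{4^s\,\Gamma(d/2+s)}{\pi^{d/2}\,\Gamma(-s)},
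\]
with $\mathsf c_s=0$ exactly when $s=0$. On this set $Q_\eps\to Q$ pointwise and $|Q_\eps(y)|\lesssim|y|^{-2-q}$, uniformly in $\eps$. Since $d\geq3$ we have $\int_0^\infty\overline G_\tau(y)\,d\tau=c_d|y|^{2-d}$ with $c_d>0$. The constant in \eqref{Defh} is
\[
\mathsf c:=c_d\,\mathsf c_s.
\]
Set $\sigma^\eps_\tau:=\int Q_\eps G_\tau$. Its Fourier series shows that $\sigma^\eps_\tau$ converges to a limit $\sigma_\tau$, and that $|\sigma^\eps_\tau|\lesssim\tau^{-1-q/2}$ for $\tau\leq1$. The kernel $\mathsf K$ agrees with the heat kernel up to a smooth function, so $C_\eps-\int_0^1\sigma_\tau^\eps\,d\tau$ converges to a finite constant $c_*$.

Normalize $|\Psi|_I=|\tPsi|_I=1$. Write $\phi_t=P_{T+t}w$, $f=f^w$, $\tf=\tf^w$ and $\Theta:=pT^{-1/2}$, so that $T^{-1}\leq\Theta\leq p^2$. By \eqref{Heat1},
\begin{equation}\label{Derivs}
|\nabla\phi|\lesssim p,\qquad|\nabla^2\phi|+|\partial_t\phi|+|\partial_t\tf|\lesssim\Theta,\qquad|\nabla^2\tf|\lesssim p^2.
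\end{equation}
Put $D_yf(x):=\frac12f(x+y)+\frac12f(x-y)-f(x)$.

\para{Step 1. Removing the mollification.} Apply Wick's formula to \eqref{Smooth}. The Wiener integrals converge in $L^2(\Omega)$ to $W^j(f)$ and $W^{ij}(f,\tf)$, by (i). The expectation of $\YY^{ij,\eps}_I$ is $\mathbf 1_{i=j}\int_0^TP_{T-t}(f_t\mu^\eps_t)\,dt$, where, since $Q_\eps G_\tau$ is even,
\[
\mu^\eps_t=\int_0^t\sigma^\eps_\tau\big(\tf_{t-\tau}-\tf_t\big)d\tau+\Big(\int_0^t\sigma^\eps_\tau\,d\tau-C_\eps\Big)\tf_t+\int_0^t\!\!\int_{\T^d}Q_\eps(y)G_\tau(y)\,D_y\tf_{t-\tau}\,dy\,d\tau.
\]
We have $\tf_{t-\tau}-\tf_t=O(\tau)$ and $D_y\tf=O(|y|^2)$, and $q<2$. So dominated convergence applies, also to the integral in $t$. Thus, almost surely,
\[
\YY^{ij}_I[\Psi,\tPsi;P_Tw](x)=W^{ij}(f,\tf)+\mathbf 1_{i=j}\int_0^TP_{T-t}(f_t\mu_t)(x)\,dt,
\]
with
\begin{equation}\label{Mean}
\mu_t=\int_0^t\sigma_\tau\big(\tf_{t-\tau}-\tf_t\big)d\tau-\Big(c_*+\int_t^1\sigma_\tau\,d\tau\Big)\tf_t+\int_0^t\!\!\int_{\T^d}Q(y)G_\tau(y)\,D_y\tf_{t-\tau}\,dy\,d\tau.
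\end{equation}

\para{Step 2. The leading term.} Fix a point $(t,x')$. The first term in \eqref{Mean} is $\lesssim\int_0^\infty\tau^{-1-q/2}\min(1,\Theta\tau)\,d\tau\lesssim\Theta^{q/2}$. The second is $\lesssim t^{-q/2}$.

For the third term, introduce $\overline f(x'+y):=\tPsi\big(t,\phi_t(x')+\nabla\phi_t(x')y\big)$ for $y\in\R^d$. By the definition of $\mathsf c$,
\[
h_{\tPsi}(t,\phi_t,\nabla\phi_t)(x')=\mathsf c_s\int_0^\infty\!\!\int_{\R^d}|y|^{-2-q}\,\overline G_\tau(y)\,D_y\overline f(x')\,dy\,d\tau.
\]
By \eqref{Derivs}, both $D_y\tf_{t-\tau}$ and $D_y\overline f$ are $\lesssim\min(1,p^2|y|^2)\leq(p|y|)^{2\beta}$. Their difference is also $\lesssim\min(1,\Theta(\tau+|y|^2))$. Therefore
\begin{equation}\label{Diff}
\big|D_y\tf_{t-\tau}(x')-D_y\overline f(x')\big|\lesssim\min(1,\Theta\tau)^{1-\beta}\Big(1+\frac{|y|^2}\tau\Big)(p|y|)^{2\beta}.
\end{equation}
Because $\beta>s$, the function $|y|^{2\beta-2-q}$ is locally integrable, and
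\begin{equation}\label{Kernel}
\int_{\R^d}|y|^{2\beta-2-q}\,\overline G_\tau(y)\Big(1+\frac{|y|^2}\tau\Big)dy\lesssim\tau^{-1-\nu}.
\end{equation}
We turn the third term of \eqref{Mean} into $h_{\tPsi}$ in three moves.
\begin{itemize}
\item[--] Replace $QG_\tau$ on $\T^d$ by $\mathsf c_s|y|^{-2-q}\overline G_\tau$ on $\R^d$. On $[-\pi,\pi]^d$ we have $G_\tau=\overline G_\tau+O(1)$, so the two kernels differ by $O(|y|^{-2-q}+G_\tau)$. The part outside this cube contributes $O(1)$. The total cost is $\lesssim p^{2\beta}$.
\item[--] Replace $\tf_{t-\tau}$ by $\overline f$. By \eqref{Diff} and \eqref{Kernel}, and since $\nu<1-\beta$, the cost is
\[
\lesssim p^{2\beta}\int_0^\infty\tau^{-1-\nu}\min(1,\Theta\tau)^{1-\beta}\,d\tau\lesssim p^{2\beta}\Theta^\nu.
\]
\item[--] Extend the integral in $\tau$ from $(0,t)$ to $(0,\infty)$. By \eqref{Kernel} the cost is $\lesssim p^{2\beta}t^{-\nu}$.
\end{itemize}
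Altogether
\[
\big\|\mu_t-h_{\tPsi}(t,\phi_t,\nabla\phi_t)\big\|\lesssim\Theta^{q/2}+t^{-q/2}+p^{2\beta}\big(\Theta^\nu+t^{-\nu}\big).
\]
Integrate over $t\in(0,T)$ and use $T^{-1}\leq\Theta\leq p^2$. The result is $\lesssim Tp^{2\beta}\Theta^\nu=\delta_T^2\varrho_T$, which proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{BH} I. Bailleul and M. Hoshino, \emph{Random models on regularity-integrability structures}. arXiv:2310.10202.

\bibitem{BM} I. Bailleul and N. Moench, \emph{Mean field singular stochastic PDEs}. arXiv:2305.02603.

\bibitem{BC} B. Bringmann and S. Cao, \emph{Global well-posedness of the dynamical sine-Gordon model up to $6\pi$}. arXiv:2410.15493.

\bibitem{BCCH} Y. Bruned, A. Chandra, I. Chevyrev and M. Hairer, \emph{Renormalising SPDEs in regularity structures}. J. Eur. Math. Soc. 23 (2021), 869--947.

\bibitem{BHZ} Y. Bruned, M. Hairer and L. Zambotti, \emph{Algebraic renormalisation of regularity structures}. Invent. Math. 215 (2019), 1039--1156.

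\bibitem{CG} R. Catellier and M. Gubinelli, \emph{Averaging along irregular curves and regularisation of ODEs}. Stochastic Process. Appl. 126 (2016), 2323--2366.

\bibitem{CFW} A. Chandra, G. de Lima Feltes and H. Weber, \emph{A priori bounds for 2-d generalised parabolic Anderson model}. arXiv:2402.05544.

\bibitem{CH} A. Chandra and M. Hairer, \emph{An analytic BPHZ theorem for regularity structures}. arXiv:1612.08138.

\bibitem{Da07} A. M. Davie, \emph{Uniqueness of solutions of stochastic differential equations}. Int. Math. Res. Not. (2007).

\bibitem{Da08} A. M. Davie, \emph{Differential equations driven by rough paths: an approach via discrete approximation}. Appl. Math. Res. Express (2008).

\bibitem{ES} S. Esquivel and F. Schwarzfischer, \emph{A priori bounds for the generalized parabolic Anderson model in the full subcritical regime}. arXiv:2608.22911.

\bibitem{Hai} M. Hairer, \emph{A theory of regularity structures}. Invent. Math. 198 (2014), 269--504.

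\bibitem{HS} M. Hairer and R. Steele, \emph{The BPHZ theorem for regularity structures via the spectral gap inequality}. arXiv:2301.10081.

\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu, \emph{Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus}. arXiv:2402.19137.

\bibitem{SZZ2} H. Shen, R. Zhu and X. Zhu, \emph{Global well-posedness for generalized parabolic Anderson model on the whole plane}. arXiv:2606.26681.

\bibitem{Tao} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes equation}. J. Amer. Math. Soc. 29 (2016), 601--674.

\bibitem{VW} A. W. van der Vaart and J. A. Wellner, \emph{Weak convergence and empirical processes}. Springer, 1996.

\end{thebibliography}

\end{document}
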